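\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\R{\mathbb R}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cP{\mathcal P}\def\cM{\mathcal M}
\def\om{\omega}\def\Om{\Omega}\def\sg{\sigma}\def\ep{\varepsilon}
\def\Ent{\mathrm H}\def\HD{\mathrm{HD}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{Smale endomorphisms with overlaps and critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ergodic measures of finite entropy for Smale skew products over countable graph directed Markov systems are exact dimensional, both on fibers and globally, and we compute their dimension. The maps are $C^{1+\alpha}$, and for the global statement the fiber maps depend on the base point in a Lipschitz way. They need not be conformal or injective, arbitrary overlaps are allowed in the base and in the fibers, and Lyapunov exponents may be infinite. The same argument proves the Eckmann--Ruelle conjecture for all $C^{1+\alpha}$ self-maps of compact manifolds, whatever their critical sets. We show that Lipschitz dependence cannot be weakened to H\"older dependence, and that exact dimensionality fails for $C^1$ horseshoes.
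\end{abstract}
\maketitle

\textbf{MSC 2020:} 37C45, 37D25, 37A35, 28A80.

\textbf{Keywords:} Smale endomorphisms, exact dimensionality, graph directed Markov systems, overlaps, Ledrappier--Young formula, hyperbolic measures.

\section{Introduction}

In this paper we study pointwise dimensions for the Smale skew product endomorphisms of Mihailescu and Urba\'nski \cite{MU2,MU3}. These have the form
$$
F(\phi_e(x),y)=(x,g_e(x,y)),
$$
where $\{\phi_e\}$ is a graph directed Markov system (GDMS) with countable alphabet and the maps $g_e(x,\cdot)$ are contractions. The main result of \cite{MU3}, Theorem 3.5 there, concerns equilibrium states of summable H\"older potentials, for systems which are conformal and satisfy the strong open set condition in the base and in the fibers. It asserts exact dimensionality of the conditional measures on fibers and of the measure itself. We remove conformality, both separation conditions, the Gibbs property and the injectivity of the maps.

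First, in Section \ref{back} we collect the facts we need about information functions and linear cocycles. In Section \ref{gaps} we use them to prove a dimension formula for stationary processes in $\R^D$.

Then, in Section \ref{gdms} we prove the main result, Theorem \ref{main}. For every ergodic measure $\mu$ on the shift with $-\sum_e\mu[e]\log\mu[e]<\infty$, its image $m$ on the Smale space, the base marginal $\nu$ and almost all fiber measures $m^x$ are exact dimensional, and
$$
\HD(m)=\HD(\nu)+\HD(m^x)=\sum_i\frac{h^-_{i-1}-h^-_i}{\chi^-_i}+\sum_i\frac{h^+_{i-1}-h^+_i}{\chi^+_i}.
$$
Here $\chi_i^\mp$ are the finite contraction rates in the base and in the fibers, and $h_i^\mp$ are conditional entropies. The maps are assumed uniformly $C^{1+\alpha}$. For the statement about $m$ we also assume that $g_e(x,y)$ is Lipschitz in $x$. Parabolic base systems are covered without inducing.

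Next, in Section \ref{hyp} we prove that every ergodic hyperbolic measure of a $C^{1+\alpha}$ self-map of a compact manifold is exact dimensional. This is the Eckmann--Ruelle conjecture \cite{ER}, with no assumption on the critical set. The result also holds for stationary measures.

Finally, in Section \ref{sharp} we show that the hypotheses cannot be dropped. For infinite entropy this is due to P\'erez \cite{Pe}. We give an example in which $g_e(x,y)$ is H\"older in $x$, with exponent as close to $1$ as we wish, and $m$ is not exact dimensional. It satisfies the hypotheses of \cite[Theorem 3.5]{MU3}, so the global assertion there needs a further assumption, such as ours. We also construct a $C^1$ horseshoe whose measure of maximal entropy is not exact dimensional.

We recall that the conjecture was proved for $C^{1+\alpha}$ diffeomorphisms by Barreira, Pesin and Schmeling \cite{BPS}, building on Ledrappier and Young \cite{LY}. Shu \cite{Sh} proved it for non-degenerate $C^2$ endomorphisms; see also \cite{QX}. For iterated function systems with overlaps, exact dimensionality is due to Feng and Hu \cite{FH} in the finite conformal case and to Mihailescu and Urba\'nski \cite{MU1} in the countable conformal case. The affine case is due to B\'ar\'any and K\"aenm\"aki \cite{BK} and, in general, to Feng \cite{Fe}, who allows singular matrices. A class of non-conformal fibered systems is studied in \cite{Mi}, and $C^1$ diffeomorphisms with dominated splitting are treated by Tong \cite{To}.

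The closest results are the recent ones of Brown and Rodriguez Hertz \cite{BRH} and of Brown and Lee \cite{BL}. They prove exact dimensionality of contracting, respectively hyperbolic, stationary measures, and of fiber measures of non-invertible skew products. Their maps are $C^{1+\alpha}$ diffeomorphisms, with logarithmic moment conditions on the maps and on their inverses. In that situation our statement on fibers over the shift is essentially contained in \cite{BRH}. We need no inverses at all. As far as we know, the global theorem for countable systems with overlaps in both directions, the case of nonlinear maps with arbitrary critical sets, and the $C^1$ counterexample are new.

The partitions and entropies in our formula are those of \cite{LY}, in the symbolic form of \cite{FH,Fe}. The proof is different, as it uses no invariant manifolds, holonomies or transverse dimensions. It is a sandwich argument in the spirit of Algoet and Cover \cite{AC}, based on Barron's lemma \cite{Ba}. The idea of treating nonlinear terms as an exponentially small perturbation of a cocycle comes from Ruelle \cite{Ru}.

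\section{Background on entropy and Lyapunov exponents}\label{back}

Throughout, $\sg$ is an invertible ergodic Borel transformation of a standard probability space $(\Om,\mu)$. We discard invariant null sets without comment. A measure $m$ on $\R^D$ is \emph{exact dimensional}, with $\HD(m)=\delta$, if $\log m(B(z,r))/\log r\to\delta$ as $r\to0$ for $m$-a.e.\ $z$.

\subsection{Information functions}
For a measurable partition $\eta$, let $\mu^\eta_\om$ be the conditional measure on the atom $\eta(\om)$. For a countable partition $\cP$ put $I(\cP|\eta)(\om)=-\log\mu^\eta_\om(\cP(\om))$ and $\Ent(\cP|\eta)=\int I(\cP|\eta)\,d\mu$. We use freely the chain rule
$$
I(\cP\vee\cP'|\eta)=I(\cP|\eta)+I(\cP'|\cP\vee\eta).
$$

Let $a$ be a Borel map from $\Om$ to a countable set $E$, and let $a_n=a\circ\sg^n$. Denote by $\cA[m,n)$ the partition defined by the symbols $a_j$, $m\le j<n$, and put $\cA=\cA[0,1)$. We always assume that $\Ent(\cA)<\infty$, and we write $h=h_\mu(\sg,\cA)$.

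\begin{lem}[Barron]\label{barron}
For each integer $s\ge2$ let at most $s^2$ triples $(\cP,\eta,q)$ be given. Here $\cP$ is a countable partition, $\eta$ is a measurable partition, and $q(P,\cdot)\ge0$, $P\in\cP$, are $\eta$-measurable functions with sum at most $1$. Then for a.e.\ $\om$, all large $s$ and all triples given for $s$,
$$
I(\cP|\eta)(\om)\le-\log q(\cP(\om),\om)+4\log s.
$$
\end{lem}

\begin{proof}
The function $q(\cP(\om),\om)\exp I(\cP|\eta)(\om)$ has integral at most $1$. So it exceeds $s^4$ on a set of measure at most $s^{-4}$, and the Borel--Cantelli lemma applies.
\end{proof}

Taking $q(P,\om)=\mu_\om^{\eta'}(P)$ with $\eta'\le\eta$, we get, in the same sense,
\begin{equation}\label{mono}
I(\cP|\eta)\le I(\cP|\eta')+4\log s.
\end{equation}
It follows that for any measurable partitions $\zeta_n\le\cA[0,\infty)$,
\begin{equation}\label{smb}
\tfrac1nI\big(\cA[-n,0)\,|\,\zeta_n\big)\longrightarrow h\quad\text{a.e.}
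\end{equation}
Indeed, for trivial $\zeta_n$ this is the Shannon--McMillan--Breiman theorem. For $\zeta_n=\cA[0,\infty)$ it follows from the chain rule and Birkhoff's theorem. By \eqref{mono} the general case lies between these two.

Now let $Z:\Om\to\R^D$ be a bounded Borel map. For each integer $s\ge2$ take a grid of cubes of side $e^{-s}$. Averaging over its translates, we can position it so that $Z$ is within $s^{-2}e^{-s}$ of a face with probability at most $2D/s^2$. Let $\cD_s$ be the partition of $\Om$ according to the cube containing $Z$. By the Borel--Cantelli lemma, for a.e.\ $\om$ and all large $s$,
\begin{equation}\label{grid}
|Z(\om')-Z(\om)|<s^{-2}e^{-s}\ \Rightarrow\ \om'\in\cD_s(\om)\ \Rightarrow\ |Z(\om')-Z(\om)|\le\sqrt D\,e^{-s}.
\end{equation}
Hence, if $I(\cD_s|\eta)/s\to\delta$ a.e., then almost all the measures $Z_*\mu^\eta_\om$ are exact dimensional, of dimension $\delta$.

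\subsection{Cocycles of non-invertible matrices}
A function $K>0$ on $\Om$ is \emph{tempered} if $\log K(\sg^n\om)=o(|n|)$ a.e. Let $L$ be a Borel map from $\Om$ to the $D\times D$ matrices, with $\log^+\|L\|$ integrable. Put $L^n(\om)=L(\sg^{n-1}\om)\cdots L(\om)$. This cocycle has finitely many Lyapunov exponents, lying in $[-\infty,\infty)$. We use the semi-invertible Oseledets theorem of Froyland, Lloyd and Quas \cite{FLQ}, with the tempered bounds of Dragi\v cevi\'c and Froyland \cite{DF}.

\begin{thm}[\cite{FLQ,DF}]\label{met}
Suppose that $[p,q]\subset\R$ contains no exponent of $L$. Then there are projections $\Pi(\om)$ with $L(\om)\Pi(\om)=\Pi(\sg\om)L(\om)$, such that $L(\om)$ maps $\ker\Pi(\om)$ isomorphically onto $\ker\Pi(\sg\om)$, and there is a tempered $K_0\ge1$ such that for $n\ge0$,
$$
\|L^n(\om)\Pi(\om)\|\le K_0(\om)e^{pn},\qquad \|L^{-n}(\om)(\mathrm{Id}-\Pi(\om))\|\le K_0(\om)e^{-qn}.
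$$
Here $L^{-n}(\om)$ is the inverse of $L^n(\sg^{-n}\om):\ker\Pi(\sg^{-n}\om)\to\ker\Pi(\om)$.
\end{thm}

\begin{lem}\label{three}
Suppose that $[p,q]$ contains no exponent of $L$. There is a tempered $K\ge1$ with the following property. If $v_m,\dots,v_n\in\R^D$ satisfy $|v_{j+1}-L(\sg^j\om)v_j|\le|v_j|/K(\sg^j\om)$ for $m\le j<n$, then for $m\le k\le n$,
$$
|v_k|\le K(\sg^m\om)e^{p(k-m)}|v_m|+K(\sg^n\om)e^{-q(n-k)}|v_n|.
$$
\end{lem}

\begin{proof}
Apply Theorem \ref{met} to $[p-\gamma,q+\gamma]$ with a small $\gamma>0$. Put $\Gamma=(e^{-p}+e^{-q})/(1-e^{-\gamma})$ and $K=\max\{2K_0,\,2\Gamma K_0\circ\sg\}$. Let $w_j=v_{j+1}-L(\sg^j\om)v_j$ and $\Pi'=\mathrm{Id}-\Pi$. With base points understood,
$$
v_k=L^{k-m}\Pi v_m+L^{k-n}\Pi'v_n+\sum_{m\le j<k}L^{k-j-1}\Pi w_j-\sum_{k\le j<n}L^{k-j-1}\Pi'w_j .
$$
For $\ep>0$ put
$$
\beta_k=K_0(\sg^m\om)e^{p(k-m)}(|v_m|+\ep)+K_0(\sg^n\om)e^{-q(n-k)}|v_n|,\qquad S=\max_k|v_k|/\beta_k.
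$$
We have $\beta_j\le e^{-p(k-j)}\beta_k$ for $j\le k$, and $\beta_j\le e^{q(j-k)}\beta_k$ for $j\ge k$. Therefore
$$
|v_k|\le\beta_k+\frac{S\beta_k}{2\Gamma}\Big(\sum_{j<k}e^{-p-\gamma(k-j-1)}+\sum_{j\ge k}e^{-q-\gamma(j+1-k)}\Big)\le\Big(1+\frac S2\Big)\beta_k .
$$
So $S\le2$, and we let $\ep\to0$.
\end{proof}

\begin{lem}\label{gaplem}
Let $\Theta$ be tempered, $\alpha>0$ and $0<t_1<t_2$. Consider finite sequences with
\begin{equation}\label{pseudo}
|v_{j+1}-L(\sg^j\om)v_j|\le\Theta(\sg^j\om)|v_j|^{1+\alpha},\qquad |v_j|\le be^{-c|j|}.
\end{equation}
For a.e.\ $\om$ and all $b,c>0$ there is $C\ge1$ such that the following hold whenever $k\ge0$ and $n\ge C(k+1)$.
\begin{itemize}
\item[(a)] If $[-t_2,-t_1]$ contains no exponent, $v_0,\dots,v_n$ satisfy \eqref{pseudo} and $|v_n|\le be^{-t_1n}$, then $|v_k|\le Ce^{-t_2k}$.
\item[(b)] If $[t_1,t_2]$ contains no exponent, $v_{-n},\dots,v_0$ satisfy \eqref{pseudo} and $|v_{-n}|\le be^{-t_1n}$, then $|v_{-k}|\le Ce^{-t_2k}$.
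\end{itemize}
\end{lem}

\begin{proof}
For (a), take $K$ from Lemma \ref{three} for $[-t_2,-t_1+2\gamma]$, where $0<2\gamma<t_1$ and $\gamma$ is small. There is $m=m(\om,b,c)\ge0$ such that $\Theta(\sg^j\om)(be^{-c|j|})^\alpha\le1/K(\sg^j\om)$ for $|j|\ge m$. So for $m\le k\le n$,
$$
|v_k|\le bK(\sg^m\om)e^{-t_2(k-m)}+bK(\sg^n\om)e^{-2\gamma n}.
$$
The last term is at most $e^{-\gamma n}\le e^{-t_2k}$ once $n/(k+1)$ is large. For $k<m$ use $|v_k|\le b$. For (b), apply Lemma \ref{three} in the same way to $[t_1-2\gamma,t_2]$, between the times $-n$ and $-m$.
\end{proof}

\section{Dimension of stationary processes with gaps}\label{gaps}

We keep $a$, $Z$ and $\cD_s$ as above, and for $\om,\om'\in\Om$ we write
$$
d_n=d_n(\om,\om')=|Z(\sg^n\om)-Z(\sg^n\om')|.
$$
For $t>0$, let $\xi_t^+$ be the partition in which $\om,\om'$ lie in the same atom when
$$
a_n(\om)=a_n(\om')\ \text{ for all }n\ge0,\qquad\text{and}\qquad\limsup_{n\to\infty}\tfrac1n\log d_n\le-t .
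$$
Let $\eta$ be the partition into level sets of a Borel function of $(a_0,a_1,\dots)$, and put $\eta_n=\cA[0,n)\vee\sg^{-n}\eta$.

\begin{dfn}
An interval $[t_1,t_2]$, $0<t_1<t_2$, is a \emph{forward $\eta$-gap} if there is a function $C:\Om\to[1,\infty)$ such that, for $k\ge0$ and $n\ge C(\om)(k+1)$,
\begin{equation}\label{gap}
\om'\in\eta_n(\om)\ \text{ and }\ d_n\le e^{-t_1n}\quad\Longrightarrow\quad d_k\le C(\om)e^{-t_2k}.
\end{equation}
If $\eta$ is trivial, we speak of a \emph{forward gap}. The process \emph{has forward $\eta$-gaps} if all but finitely many $t>0$ lie in the interior of such an interval.
\end{dfn}

The least admissible integer $C(\om)$ has coanalytic sublevel sets, so we may take $C$ measurable.

\begin{lem}\label{meas}
If $[t_1,t_2]$ is a forward $\eta$-gap, then $\xi=\xi_t^+$ does not depend on $t\in(t_1,t_2]$. It is a measurable partition, $\sg^j\xi=\xi\vee\cA[-j,0)$ for $j\ge1$, and
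\begin{equation}\label{leaf}
\xi(\om)=\{\om'\in\cA[0,\infty)(\om):\ d_k\le C(\om)e^{-t_2k}\text{ for all }k\ge0\}.
\end{equation}
\end{lem}

\begin{proof}
If $\om'\in\xi_t^+(\om)$ with $t>t_1$, the hypothesis of \eqref{gap} holds for all large $n$. This gives \eqref{leaf} and the independence of $t$. The formula for $\sg^j\xi$ is immediate from the definition.

Give $\Om$ a compatible Polish topology. By Lusin's theorem there are compact sets $\Lambda_1\subset\Lambda_2\subset\dots$, with union of full measure, on each of which $C$ is bounded and all $a_n$ and $Z\circ\sg^n$ are continuous. By \eqref{leaf}, the relation $\om'\in\xi(\om)$ is closed in each $\Lambda_i\times\Lambda_i$. So the $\xi$-saturation in $\bigcup_i\Lambda_i$ of a compact subset of $\Lambda_j$ is $\sigma$-compact. Apply this to the intersections of the sets $\Lambda_j$ with closed balls from a countable base. We obtain countably many saturated Borel sets which separate the atoms.
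\end{proof}

If the process has forward $\eta$-gaps, we can thus define
$$
h^+(t)=\Ent\big(\cA[-1,0)\,|\,\xi_t^+\big)\in[0,h],\qquad \delta^+=\int_0^\infty\frac{h-h^+(t)}{t^2}\,dt .
$$
The function $h^+$ is locally constant outside a finite set $\{\chi_1<\dots<\chi_r\}$. Let $h_i^+$ be its value on $(\chi_i,\chi_{i+1})$, where $\chi_0=0$ and $\chi_{r+1}=\infty$. If $\delta^+<\infty$, then
\begin{equation}\label{LYsum}
h_0^+=h\qquad\text{and}\qquad\delta^+=\sum_{i=1}^r\frac{h^+_{i-1}-h_i^+}{\chi_i}.
\end{equation}

Replacing $(\sg,a)$ by $(\sg^{-1},a_{-1})$, we define \emph{backward gaps}, $\xi_t^-$, $h^-(t)=\Ent(\cA|\xi_t^-)$ and $\delta^-$. These involve the symbols $a_{-1},a_{-2},\dots$ and the distances $d_{-n}$.

The next proposition is the central step. It measures how much of the past remains unknown when $Z$ is known with precision $e^{-s}$.

\begin{prop}\label{core}
Assume that the process has forward $\eta$-gaps. Let $M\ge1$ be an integer, and let $\zeta_s$ be measurable partitions with $\eta\le\zeta_s\le\cA[0,\infty)$. Then a.e.,
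$$
\lim_{s\to\infty}\frac1sI\big(\cA[-Ms,0)\,|\,\cD_s\vee\zeta_s\big)=\int_0^Mh^+(1/u)\,du .
$$
\end{prop}

\begin{proof}
By \eqref{mono}, it is enough to prove the lower bound for $\zeta_s=\cA[0,\infty)$ and the upper bound for $\zeta_s=\eta$. For $0\le u<u'\le M$ put $k=\lfloor us\rfloor$, $k'=\lfloor u's\rfloor$ and
$$
J_s(u,u')=I\big(\cA[-k',-k)\,|\,\cA[-k,0)\vee\cD_s\vee\zeta_s\big).
$$
This is non-negative, and by the chain rule it is additive over adjacent intervals. Lemma \ref{barron} with the product weights $\prod_j\mu(a=e_j)$, together with Birkhoff's theorem, gives $\limsup J_s(u,u')/s\le(u'-u)\Ent(\cA)$.

Up to a set of arbitrarily small length, $[0,M]$ is a finite union of non-overlapping intervals $[u,u']$ with
$$
t_1<1/u'<1/u<t_2
$$
for some forward $\eta$-gap $[t_1,t_2]$. Fix such an interval. Let $\xi$ be as in Lemma \ref{meas}, and put $g=I(\cA[-1,0)|\xi)$ and $h_*=\int g\,d\mu$. It remains to bound $J_s=J_s(u,u')$ by $(u'-u)h_*s+o(s)$, from below and from above respectively.

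\smallskip
\emph{Lower bound, with $\zeta_s=\cA[0,\infty)$.} Choose $C_0$ with $\mu(C\le C_0)>0$. Let $l=l(s,\om)$ be the least integer $l\ge k$ with $C(\sg^{-l}\om)\le C_0$. By Birkhoff's theorem $l=k+o(s)$, so $l<k'$ for large $s$.

By \eqref{leaf}, every $\om'\in(\sg^l\xi)(\om)$ satisfies $d_0\le C_0e^{-t_2l}$. Since $t_2u>1$, it follows from \eqref{grid} that $(\sg^l\xi)(\om)\subset\cD_s(\om)$ for large $s$. Also $\sg^l\xi\ge\cA[-l,\infty)$. We apply \eqref{mono} simultaneously to all possible values of $l\in[k,k')$, and obtain at the point $\om$
\begin{align*}
J_s&\ge I\big(\cA[-k',-l)\,|\,\cA[-l,\infty)\vee\cD_s\big)\\
&\ge I\big(\cA[-k',-l)\,|\,\sg^l\xi\vee\cD_s\big)-4\log s\\
&=I\big(\cA[-k',-l)\,|\,\sg^l\xi\big)-4\log s=\sum_{j=l}^{k'-1}g(\sg^{-j}\om)-4\log s .
\end{align*}
The last equality uses the chain rule and $\sg^j\xi=\xi\vee\cA[-j,0)$. By Birkhoff's theorem, the sum is $(u'-u)h_*s+o(s)$.

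\smallskip
\emph{Upper bound, with $\zeta_s=\eta$.} Let $p(e,\om)=\mu^\xi_\om(a_{-1}=e)$. This is constant on atoms of $\xi$, and $g(\om)=-\log p(a_{-1}(\om),\om)$. Fix $\ep\in(0,1)$. Choose a compact set $\Lambda$ on which $C$ and $g$ are bounded and all the functions $a_n$, $Z\circ\sg^n$, $p(e,\cdot)$ are continuous, and so large that
$$
\int_{\Om\setminus\Lambda}\big(\log(1/\ep)+I(\cA[-1,0))\big)\,d\mu<\ep .
$$
We claim that there is $n_0$ such that for $n\ge n_0$ and $\om,\om'\in\Lambda$,
\begin{equation}\label{claim}
\om'\in\eta_n(\om)\ \text{ and }\ d_n\le e^{-t_1n}\quad\Longrightarrow\quad p(a_{-1}(\om),\om')\ge e^{-\ep}p(a_{-1}(\om),\om).
\end{equation}
Otherwise there are counterexamples with $n\to\infty$ which converge to a pair $(\om,\om')\in\Lambda\times\Lambda$. By continuity and \eqref{gap}, this pair has the same symbols $a_j$, and $d_j\le e^{-t_2j}\sup_\Lambda C$, for all $j\ge0$. Hence $\om'\in\xi(\om)$, and $p(a_{-1}(\om),\om')=p(a_{-1}(\om),\om)>0$. By continuity again, this contradicts the failure of \eqref{claim} along the sequence.

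For $k\le j<k'$ let $\rho_j=\eta_j\vee\sg^{-j}\cD_s$, and define
$$
q_j(e,\om)=(1-\ep)\inf\{p(e,\om'):\om'\in\Lambda\cap\rho_j(\om)\}+\ep\,\mu(a=e),
$$
where the infimum of the empty set is taken to be $0$. This is a universally measurable function of the atom $\rho_j(\om)$, and $\sum_eq_j(e,\om)\le1$. For large $s$ we have $j\ge n_0$ and $\sqrt De^{-s}\le e^{-t_1j}$, because $t_1u'<1$. So \eqref{claim} gives $-\log q_j(a_{-1}(\om),\om)\le G(\om)$, where
$$
G=\begin{cases}g+\ep-\log(1-\ep)&\text{on }\Lambda,\\ \log(1/\ep)+I(\cA[-1,0))&\text{on }\Om\setminus\Lambda.\end{cases}
$$

Now $\sg^j\rho_j=\cA[-j,0)\vee\eta\vee\cD_s$. Fix an atom of $\cA[-k,0)\vee\eta\vee\cD_s$. On it, the factor $q_j(a_{-j-1}(\om),\sg^{-j}\om)$ depends only on $a_{-j-1},\dots,a_{-k-1}$, and its sum over the values of $a_{-j-1}$ is at most $1$. So the product of these factors over $k\le j<k'$ assigns weights of total mass at most $1$ to the words $a_{-k'}\dots a_{-k-1}$ which occur on that atom. By Lemma \ref{barron},
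$$
J_s\le\sum_{j=k}^{k'-1}G(\sg^{-j}\om)+4\log s
$$
for large $s$. Since $\int G\,d\mu\le h_*+2\ep-\log(1-\ep)$, we conclude by Birkhoff's theorem, letting $\ep\to0$.
\end{proof}

\begin{thm}\label{abs}
Let $c>0$, and let $b$ be a finite function on $\Om$.
\begin{itemize}
\item[(a)] Assume that the process has forward $\eta$-gaps, and that $d_0\le b(\om)e^{-cn}$ for all $n\ge1$ and $\om'\in(\cA[-n,0)\vee\eta)(\om)$. Then for a.e.\ $\om$ the measure $Z_*\mu_\om^\eta$ is exact dimensional, of dimension $\delta^+$.
\item[(b)] Assume that the process has forward and backward gaps, and that $d_0\le b(\om)e^{-cn}$ for all $n\ge1$ and $\om'\in\cA[-n,n)(\om)$. Then $Z_*\mu$ is exact dimensional, of dimension $\delta^++\delta^-$.
\end{itemize}
\end{thm}

\begin{proof}
Take an integer $M>1/c$, and let $N=Ms$. In case (b), \eqref{grid} shows that $\cA[-N,N)(\om)\subset\cD_s(\om)$ for large $s$. Then, by the chain rule,
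$$
I(\cD_s)=I(\cA[-N,N))-I\big(\cA[0,N)\,|\,\cD_s\big)-I\big(\cA[-N,0)\,|\,\cD_s\vee\cA[0,N)\big).
$$
The first term on the right is $2Nh+o(s)$, by the chain rule and \eqref{smb}. To the second we apply Proposition \ref{core} for the reversed process, with $\zeta_s$ trivial. To the third we apply it with $\zeta_s=\cA[0,N)$. Thus
$$
\frac1sI(\cD_s)\longrightarrow\int_0^M\big(2h-h^+(1/u)-h^-(1/u)\big)\,du\quad\text{a.e.}
$$
The left side does not depend on $M$. Letting $M\to\infty$ and substituting $t=1/u$, we see that the limit is $\delta^++\delta^-$, and that this number is finite. In case (a) we argue in the same way, starting from
\[
I(\cD_s|\eta)=I\big(\cA[-N,0)\,|\,\eta\big)-I\big(\cA[-N,0)\,|\,\cD_s\vee\eta\big).\qedhere
\]
\end{proof}

\section{Skew products over graph directed Markov systems with overlaps}\label{gdms}

Let $V$ be a finite set of vertices and $E$ a countable set of edges, with maps $i,t:E\to V$. Let $A:E\times E\to\{0,1\}$ be an incidence matrix, so that $A_{ee'}=1$ implies $t(e)=i(e')$. Let $X_v\subset\R^d$, $v\in V$, and $Y\subset\R^{d'}$ be compact sets, and consider Borel maps
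$$
\phi_e:X_{t(e)}\to X_{i(e)},\qquad g_e:X_{t(e)}\times Y\to Y,\qquad e\in E.
$$
A skew product $F(x,y)=(f(x),g(x,y))$ as in \cite{MU3} corresponds to $g_e(x,y)=g(\phi_e(x),y)$. Let $\Om=E_A$ be the two-sided shift and $a(\om)=\om_0$. Let $\mu$ be an ergodic shift-invariant measure with
\begin{equation}\label{finent}
-\sum_{e\in E}\mu[e]\log\mu[e]<\infty .
\end{equation}

A family of maps $\psi$ is \emph{uniformly $C^{1+\alpha}$} if there are a constant $\Theta$ and matrices $D\psi(z)$, Borel in $z$ and in the parameters, with
\begin{equation}\label{taylor}
\|D\psi(z)\|\le\Theta,\qquad|\psi(z')-\psi(z)-D\psi(z)(z'-z)|\le\Theta|z'-z|^{1+\alpha}.
\end{equation}
We fix $\alpha>0$ and consider the following conditions.
\begin{itemize}
\item[(A1)] The maps $\phi_e$ are uniformly $C^{1+\alpha}$ and $\Lip(\phi_e)\le1$. For some word $w$ with $\mu[w]>0$, the composition $\phi_w$ has $\Lip(\phi_w)<1$.
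\item[(A2)] The maps $g_e(x,\cdot)$ are uniformly $C^{1+\alpha}$, with Lipschitz constants at most $\lambda<1$.
\item[(A3)] There is $\kappa$ such that $|g_e(x,y)-g_e(x',y)|\le\kappa|x-x'|$ for all $e,x,x',y$.
\end{itemize}
Conditions (A1) and (A2) hold for conformal contractions with the bounded distortion properties of \cite{MU3}, defined on fixed neighborhoods of $X_v$ and $Y$.

Counting disjoint occurrences of $w$ by Birkhoff's theorem, we find $c>0$ and a finite function $b$ such that
\begin{equation}\label{contr}
\Lip(\phi_{\om_0\dots\om_{n-1}})+\Lip(\phi_{\om_{-n}\dots\om_{-1}})\le b(\om)e^{-cn}.
\end{equation}
So for a.e.\ $\om$ there are unique sequences $x_n\in X_{i(\om_n)}$ and $y_n\in Y$, $n\in\mathbb Z$, with
$$
x_n=\phi_{\om_n}(x_{n+1}),\qquad y_{n+1}=g_{\om_n}(x_{n+1},y_n).
$$
Let $m$ be the distribution of $(x_0,y_0)$, let $\nu$ be that of $x_0$, and let $m^x$ be the conditional measures of $m$ on the fibers $\{x\}\times Y$. In the setting of \cite{MU3}, if $\mu$ is a Gibbs state, then $m$ is the equilibrium measure considered there.

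Let $-\chi_1^+>-\chi_2^+>\dots$ be the finite negative exponents of the fiber cocycle $D_yg_{\om_0}(x_1,y_0)$ over $\sg$. Let $-\chi_1^->-\chi_2^->\dots$ be those of the base cocycle $D\phi_{\om_{-1}}(x_0)$ over $\sg^{-1}$. Define $\xi_t^+$ and $h_i^+$ using $Z=y_0$, and define $\xi_t^-$ and $h_i^-$ using $Z=x_0$. Thus $h_i^\pm=h^\pm(t)$ for $\chi_i^\pm<t<\chi^\pm_{i+1}$.

\begin{thm}\label{main}
Assume \eqref{finent}, {\rm(A1)} and {\rm(A2)}. Then $h_0^\pm=h$, and the following hold.
\begin{itemize}
\item[(a)] The measure $\nu$ is exact dimensional, and $\HD(\nu)=\sum_i(h^-_{i-1}-h_i^-)/\chi_i^-$.
\item[(b)] For $\nu$-a.e.\ $x$ the measure $m^x$ is exact dimensional, and
$$
\HD(m^x)=\sum_i(h^+_{i-1}-h_i^+)/\chi_i^+.
$$
The same is true for the conditional distributions of $y_0$ given $(\om_n)_{n\ge0}$.
\item[(c)] If also {\rm(A3)} holds, then $m$ is exact dimensional, and
$$
\HD(m)=\HD(\nu)+\HD(m^x).
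$$
\end{itemize}
\end{thm}

\begin{proof}
For two sequences $\om,\om'$ write $u_j=x_j'-x_j$ and $v_j=y_j'-y_j$.

We begin with (b). Let $Z=y_0$, and let $\eta$ be the partition according to $x_0$, or else $\eta=\cA[0,\infty)$. If $\om'\in\eta_n(\om)$, then $u_j=0$ for $0\le j\le n$. So $y_j$ and $y_j'$ are moved by the same maps, and by (A2) the vectors $v_0,\dots,v_n$ satisfy \eqref{pseudo} for the fiber cocycle. By Lemma \ref{gaplem}(a), every interval $[t_1,t_2]$ containing no $\chi_i^+$ is a forward $\eta$-gap. Similarly, $\om'\in(\cA[-n,0)\vee\eta)(\om)$ implies $|v_0|\le\lambda^n\diam Y$. Now Theorem \ref{abs}(a) and \eqref{LYsum} give (b).

Next assume (A3), and let $Z=(x_0,y_0)$ and $\kappa'=\kappa/(1-\lambda)$. Suppose that $\om'\in\cA[l,n)(\om)$. Then $|u_j|\le|u_{j+1}|$ and $|v_{j+1}|\le\lambda|v_j|+\kappa|u_{j+1}|$ for $l\le j<n$. Hence
\begin{equation}\label{cross}
|v_j|\le\lambda^{j-l}|v_l|+\kappa'|u_j|,\qquad l\le j\le n.
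\end{equation}
By \eqref{contr} and \eqref{cross}, $d_0$ is exponentially small in $n$ on $\cA[-n,n)(\om)$, as required in Theorem \ref{abs}(b).

\emph{Forward gaps.} Suppose that $[t_1,t_2]$ contains no $\chi_i^+$. Let $\om'\in\cA[0,n)(\om)$ and $d_n\le e^{-t_1n}$. Then $|u_j|\le e^{-t_1n}$ for $0\le j\le n$. Put $\tilde y_0=y_0'$ and $\tilde y_{j+1}=g_{\om_j}(x_{j+1},\tilde y_j)$. By (A2) and (A3), $|\tilde y_j-y_j'|\le\kappa'e^{-t_1n}$ for $0\le j\le n$. The vectors $\tilde y_j-y_j$ satisfy \eqref{pseudo}, and $|\tilde y_n-y_n|\le(1+\kappa')e^{-t_1n}$. So for $n\ge C(k+1)$, Lemma \ref{gaplem}(a) gives
$$
d_k\le Ce^{-t_2k}+(1+\kappa')e^{-t_1n}.
$$
After enlarging $C$, this is \eqref{gap}.

\emph{Backward gaps.} Suppose that $[t_1,t_2]$ contains no $\chi_i^-$. Let $\om'\in\cA[-n,0)(\om)$ and $d_{-n}\le e^{-t_1n}$. By (A1) and \eqref{contr}, the vectors $u_0,u_{-1},\dots,u_{-n}$ satisfy \eqref{pseudo} for the base cocycle over $\sg^{-1}$. Lemma \ref{gaplem}(a) gives $|u_{-k}|\le Ce^{-t_2k}$ for $n\ge C(k+1)$. By \eqref{cross}, $|v_{-k}|\le e^{-t_1n}+\kappa'|u_{-k}|$. So $[t_1,t_2]$ is a backward gap.

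By Theorem \ref{abs}(b), $m$ is exact dimensional, of dimension $\delta^++\delta^-$ computed for $Z=(x_0,y_0)$. If $\om,\om'$ have the same future, then $u_n=0$ for $n\ge0$. If they have the same past, then letting $l\to-\infty$ in \eqref{cross} gives $|v_{-n}|\le\kappa'|u_{-n}|$ for $n\ge0$. So the partitions $\xi_t^+$ and $\xi_t^-$ of $(x_0,y_0)$ are those of $y_0$ and of $x_0$ respectively. By \eqref{LYsum}, $\HD(m)$ is the sum of the expressions in (a) and (b). Taking for $Y$ a single point, so that (A3) holds and $\delta^+=0$, we get (a). Then (c) follows.
\end{proof}

\subsection{Conformal systems}
Suppose that the maps $\phi_e$ and $g_e(x,\cdot)$ are injective and conformal. Their Lyapunov exponents
$$
\chi_f=-\int\log\|D\phi_{\om_0}(x_1)\|\,d\mu,\qquad\chi_F=-\int\log\|D_yg_{\om_0}(x_1,y_0)\|\,d\mu
$$
lie in $(0,\infty]$. We put $1/\infty=0$.

\begin{cor}\label{conf}
In this case the dimensions in Theorem \ref{main} are
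$$
\HD(\nu)=\frac{h-\Ent\big(\om_0\,|\,(\om_n)_{n<0},\,x_0\big)}{\chi_f},\qquad
\HD(m^x)=\frac{h-\Ent\big(\om_{-1}\,|\,(\om_n)_{n\ge0},\,y_0\big)}{\chi_F}.
$$
\end{cor}

\begin{proof}
If $\chi_F=\infty$, the sum in Theorem \ref{main}(b) is empty. Otherwise $\|D_yg_{\om_0}(x_1,y_0)\|$ is tempered. Let $\om,\om'$ have the same future and $y_0\ne y_0'$. The vectors $v_n$ are non-zero and decay exponentially, so \eqref{taylor} gives
$$
|v_{n+1}|/|v_n|=(1+o(1))\,\|D_yg_{\om_n}(x_{n+1},y_n)\|.
$$
Thus $\frac1n\log|v_n|\to-\chi_F$. Therefore, for $t>\chi_F$, the partition $\xi_t^+$ is the one defined by the future and $y_0$. The base is treated in the same way.
\end{proof}

Under the hypotheses of \cite{MU3} both conditional entropies vanish, by the argument of \cite[Lemma 3.2]{MU3}. Indeed, the set $\{y_0\in\Int Y\}$ is open, non-empty and forward invariant. So it has full measure when $\mu$ is ergodic and fully supported. The open set condition then determines $\om_{-1}$ from the future and $y_0$, and the base is similar. We recover the values $h/\chi_f$ and $h/\chi_F$.

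\subsection{Parabolic systems and natural extensions}
Condition (A1) allows neutral fixed points. For example, it holds for the inverse branches of a Manneville--Pomeau map and for the backward continued fraction system $x\mapsto1/(e-x)$, $e\ge2$, unless $\mu$ is the point mass at the parabolic sequence. So Theorem \ref{main} applies to these systems without passing to a jump transformation.

For the natural extension of an iterated function system one has $g_e(x,y)=\phi_e(y)$, and (A3) is automatic. This includes the Gauss system, whose branches are $\frac12$-Lipschitz in the coordinate $\log(1+y)$.

\section{Hyperbolic measures of smooth endomorphisms}\label{hyp}

We now drop the skew product structure. Let $X\subset\R^D$ be compact, and let $(f_i)$ be a countable family of maps from $X$ to $\R^D$. Suppose that $f_i$ is $\Theta_i$-Lipschitz and satisfies \eqref{taylor} with the constant $\Theta_i\ge1$.

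\begin{thm}\label{ER}
Let $\om\mapsto i(\om)$ define a countable partition of $\Om$ of finite entropy, and suppose that $\int\log\Theta_{i(\om)}\,d\mu<\infty$. Let $Z:\Om\to X$ be Borel, with $Z(\sg\om)=f_{i(\om)}(Z(\om))$. If $0$ is not an exponent of the cocycle $L(\om)=Df_{i(\om)}(Z(\om))$, then $Z_*\mu$ is exact dimensional.
\end{thm}

\begin{proof}
We construct a partition $\cA$ following Ma\~n\'e \cite{Ma}, and check the hypotheses of Theorem \ref{abs}(b). Write $\Theta(\om)=\Theta_{i(\om)}$; this function is tempered. Choose $c>0$ such that $[-c,c]$ contains no exponent, and take $K$ from Lemma \ref{three} for this interval. The function $\rho=(\Theta K)^{-1/\alpha}$ is tempered. So for small $\rho_0>0$ the set
$$
\Lambda=\{\om:\rho(\sg^j\om)\ge\rho_02^{-j}\text{ for all }j\ge0\}
$$
has positive measure. Let $R$ be the first return time to $\Lambda$, and for $\om\in\Lambda$ put
$$
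N(\om)=\Big\lceil\log(1/\rho_0)+\sum_{0\le j<R(\om)}\log\big(2\Theta(\sg^j\om)\big)\Big\rceil .
$$
By Kac's formula, $N$ is integrable on $\Lambda$. Let the symbol $a(\om)$ record $i(\om)$ and whether $\om\in\Lambda$. If $\om\in\Lambda$, let it also record $N(\om)$ and the cube containing $Z(\om)$ in a fixed grid of cubes of diameter $e^{-N(\om)}$. An integrable variable with positive integer values has finite entropy, and only $O(e^{DN})$ cubes meet $X$. Hence $\Ent(\cA)<\infty$.

Suppose that $\sg^l\om\in\Lambda$ and $\om'\in\cA[l,n)(\om)$. For $l\le j<n$, let $l'\in[l,j]$ be the time of the last visit of $\om$ to $\Lambda$. By the choice of $N$ and the Lipschitz bounds, $d_j\le\rho_02^{-(j-l')}\le\rho(\sg^j\om)$. So Lemma \ref{three} applies to $v_j=Z(\sg^j\om')-Z(\sg^j\om)$, and gives
\begin{equation}\label{hypb}
d_j\le K(\sg^l\om)e^{-c(j-l)}d_l+K(\sg^n\om)e^{-c(n-j)}d_n,\qquad l\le j\le n.
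\end{equation}
Let $l(n)$ be the time of the first visit of $\om$ to $\Lambda$ in $[-n,\infty)$. By Birkhoff's theorem,
$$
l(n)=-n+o(n),\qquad\prod_{-n\le j<l(n)}\Theta(\sg^j\om)=e^{o(n)}.
$$
Below, $b$ denotes constants which depend on $\om$ and $t_1$, but not on $n$ or $\om'$. Also $c'=\min\{c,t_1/2\}$.

If $\om'\in\cA[-n,n)(\om)$, then \eqref{hypb} with $l=l(n)$ gives $d_0\le be^{-cn/2}$.

If $\om'\in\cA[0,n)(\om)$ and $d_n\le e^{-t_1n}$, then \eqref{hypb} with $l=l(0)$ gives $d_j\le be^{-c'j}$ for $0\le j\le n$. So \eqref{pseudo} holds. By Lemma \ref{gaplem}(a), the process has forward gaps.

If $\om'\in\cA[-n,0)(\om)$ and $d_{-n}\le e^{-t_1n}$, then $d_j\le e^{-t_1n+o(n)}$ for $-n\le j\le l(n)$. Using \eqref{hypb} between the times $l(n)$ and $0$, we get $d_j\le be^{-c'|j|}$ for all $-n\le j\le0$. By Lemma \ref{gaplem}(b), the process has backward gaps.

Thus $Z_*\mu$ is exact dimensional, of dimension $\delta^++\delta^-$.
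\end{proof}

\begin{cor}\label{endo}
Let $\cM$ be a compact smooth manifold and $\alpha>0$.
\begin{itemize}
\item[(a)] If $f:\cM\to\cM$ is any $C^{1+\alpha}$ map, then every ergodic $f$-invariant probability measure without zero Lyapunov exponents is exact dimensional.
\item[(b)] Let $f_i:\cM\to\cM$ be $C^{1+\alpha}$ maps, chosen independently with probabilities $p_i$. Assume that $-\sum p_i\log p_i<\infty$ and $\sum p_i\log^+\|f_i\|_{C^{1+\alpha}}<\infty$. Then every ergodic stationary measure without zero Lyapunov exponents is exact dimensional.
\end{itemize}
In both cases the exponent $-\infty$ is allowed.
\end{cor}

\begin{proof}
Embed $\cM$ in $\R^D$, and precompose the maps with the nearest point projection from a tubular neighborhood. This adds only the exponent $-\infty$. Apply Theorem \ref{ER} with $X=\cM$, taking for $\Om$ the natural extension of $f$ in (a), and that of the one-sided skew product over the Bernoulli shift in (b).
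\end{proof}

Zero exponents must be excluded, by the examples of Ledrappier and Misiurewicz \cite{LM}.

\section{Sharpness of the hypotheses}\label{sharp}

\subsection{Infinite entropy}
Take the Bernoulli measure for the Gauss system with $p_n$ proportional to $1/(n\log^2(n+1))$. It is the Gibbs state of a summable potential, and it has infinite entropy. By the theorem of P\'erez \cite{Pe}, its projection $\nu$ has lower pointwise dimension $0$ and upper pointwise dimension $1/2$ almost everywhere. For the natural extension we have $m^x=\nu$, and when $Y$ is a point we have $m=\nu$. So each part of Theorem \ref{main} fails without \eqref{finent}.

\subsection{H\"older dependence on the base point}

\begin{prop}\label{holder}
For every $\theta<1$ there is a system of similarities on two symbols, strongly separated in the base and in the fibers, such that $g_e(x,y)$ is $\theta$-H\"older in $x$ and the image $m$ of the $(\frac12,\frac12)$ Bernoulli measure is not exact dimensional.
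\end{prop}

\begin{proof}
We may assume that $\theta\ge1/2$. Let $\phi_e(x)=(x+8e)/9$ on $[0,1]$, for $e\in\{0,1\}$. Choose $r_0=1$ and $r_{n+1}/r_n\in\{9^{-1},9^{-\theta}\}$, alternating on such long blocks that $-\frac1n\log_9r_n$ has lower limit $\theta$ and upper limit $1$. On the limit set define $W(x_0(\om))=\sum_{n\ge0}\om_nr_n$.

If $\om,\om'$ first differ at the place $n\ge0$, then $|x_0-x_0'|\asymp9^{-n}$ and $|W(x_0)-W(x_0')|\in[r_n/2,3r_n/2]$. Also $9^{-n}\le r_n\le9^{-\theta n}$. So $W$ extends to a $\theta$-H\"older function from $[0,1]$ to $[0,3/2]$. Let $Y$ be the closed disc of radius $9$ about $0$ in $\R^2$, and put
$$
g_e\big(x,(z_1,z_2)\big)=\Big(\frac{z_1}9+6e-3,\ \frac{z_2-W(\phi_e(x))}9+W(x)\Big).
$$
The images of $Y$ for $e=0,1$ are disjoint discs in $\Int Y$.

The second coordinate of $y_0$ is $W(x_0)$. The first depends only on the past, and its distribution is Ahlfors regular of dimension $\delta=\log2/\log9$. So $m$ is the product of this distribution and the distribution of $(x_0,W(x_0))$. The latter gives mass $\asymp2^{-n}$ to balls of radius $r_n$ centered on its support. Hence $m$ has lower pointwise dimension $2\delta$ and upper pointwise dimension $\delta+\delta/\theta$ at every point of its support.
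\end{proof}

In this example $\nu$ and all $m^x$ are exact dimensional. So these two properties alone do not imply that $m$ is, contrary to what is stated in \cite[Theorem 2.16]{MU3}.

\subsection{Maps of class $C^1$}

\begin{prop}\label{C1}
There are contracting $C^1$ diffeomorphisms $\phi_0,\phi_1$ of $\R^2$, mapping a closed ball onto disjoint subsets of its interior, such that the projection $\nu$ of the $(\frac12,\frac12)$ Bernoulli measure has no pointwise dimension at $\nu$-a.e.\ point.
\end{prop}

\begin{proof}
We use the $\ell^1$ norm on $\R^2$. Let $c_0=1/2$, $c_1=4$ and $L_e=\mathrm{diag}(c_e,1)$. We construct approximate orbits of these matrices which grow at some scales and not at others, and then realize them by $C^1$ maps.

\emph{Step 1: approximate orbits.} Let $\ep_n=\ep/\log(n+3)$, with a small $\ep\in(0,1)$. Choose positive integers $N_k$ with $N_{k+1}>2N_k^2$, and let $S=\bigcup_{k\text{ even}}[N_k,2N_k^2]$. Define $u(w)=(P(w),Q(w))$ for finite binary words $w$ as follows. Put $u(\emptyset)=(1,1)$, and for $|w|=n$ put
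$$
Q(ew)=Q(w)+\ep_nP(w),\qquad
P(ew)=\begin{cases}\ep_n&\text{if }n\in S\text{ and }P(w)\le\ep_nQ(w),\\ c_eP(w)&\text{otherwise.}\end{cases}
$$
We call this \emph{step} $n$, and in the first case we call it a \emph{reset}. Since $Q\ge1$, we have $|u(ew)|\le5|u(w)|$ and $|u(ew)-L_eu(w)|\le4\ep_n|u(w)|$. Now put
$$
U(w)=\sum_z100^{-|z|}u(wz),
$$
the sum being over all finite words $z$. All these vectors are positive. Hence $u(w)\le U(w)$ and $U(we)\le100\,U(w)$ in each coordinate, and
\begin{equation}\label{approx}
|U(ew)-L_eU(w)|\le4\ep_{|w|}|U(w)|.
\end{equation}

\emph{Step 2: the maps.} Let $\lambda=1/300$ and $\om|_n=\om_0\dots\om_{n-1}$. Put
$$
\pi(\om)=\sum_{n\ge0}\om_n\lambda^nU(\om|_n),\qquad r_n=r_n(\om)=\lambda^n|U(\om|_n)|.
$$
Then $r_{n+1}\le r_n/3$. If $\om,\om'$ first differ at the place $n$, then
\begin{equation}\label{sep}
r_n/2\le|\pi(\om)-\pi(\om')|\le3r_n/2.
\end{equation}
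So $\pi$ is a homeomorphism onto a compact set $J$. Define $R_e$ on $J$ by $R_e(\pi(\om))=\pi(e\om)-\lambda L_e\pi(\om)$. For $\om,\om'$ as above, \eqref{approx} and \eqref{sep} give
$$
|R_e(\pi(\om))-R_e(\pi(\om'))|\le12\lambda\ep_nr_n\le24\lambda\ep_n|\pi(\om)-\pi(\om')|.
$$
Thus the difference quotients of $R_e$ are at most $\ep$, and they tend to $0$ uniformly as the points approach each other. By Whitney's extension theorem \cite{Wh}, $R_e$ extends to a $C^1$ map of $\R^2$ with $DR_e=0$ on $J$ and $\|DR_e\|$ at most an absolute constant times $\ep$.

For small $\ep$, the maps $\phi_e=\lambda L_e+R_e$ are therefore diffeomorphisms with Lipschitz constants at most $1/50$, and $\phi_e(\pi(\om))=\pi(e\om)$. Since $\phi_0(0)=0$ and $\phi_1(0)=U(\emptyset)$, the ball of radius $2|U(\emptyset)|$ about $0$ has the required property.

\emph{Step 3: the dimension.} Let $\om$ be typical, $N=N_k$, $n=N^2$ and $w=\om|_n$.

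If $k$ is odd, none of the steps $N,\dots,n-1$ is a reset. By the law of large numbers,
$$
|U(w)|\ge P(w)\ge\ep_N2^{-N}\prod_{j<n-N}c_{\om_j}=2^{n/2+o(n)}.
$$

Let $k$ be even, and put $l=\lceil2\log_2(1/\ep_{2n})\rceil=O(\log\log n)$. Any $l+1$ consecutive steps in $[N,2n]$ which add the letter $0$ include a reset. Indeed, if the first $l$ of them do not, they replace the initial value $P_0$ of $P$ by $2^{-l}P_0\le\ep_{2n}^2P_0$. Meanwhile $Q$ becomes at least $\ep_{2n}P_0$, so the next step is a reset.

A given block of $N$ letters contains no run of $l+1$ zeros with probability at most $(1-2^{-l-1})^{\lfloor N/(l+1)\rfloor}$, which is at most $e^{-\sqrt N}$ for large $k$. By the Borel--Cantelli lemma, for large $k$ every block of $N$ letters of $w$ contains such a run. So when $u(wz)$ is computed with $|z|\le n$, we have $P\le4^N$ from length $|z|+2N$ on. Thus
$$
|u(wz)|\le2\cdot5^{|z|+2N}+(n+1)4^N\qquad\text{for }|z|\le n.
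$$
For $|z|>n$ we have $|u(wz)|\le2\cdot25^{|z|}$. Summing over $z$ gives $1\le|U(w)|\le e^{O(\sqrt n)}$.

Finally, \eqref{sep} gives $\nu(B(\pi(\om),r_n/3))\le2^{-n}\le\nu(B(\pi(\om),2r_n))$. By the even $k$, the lower pointwise dimension at $\pi(\om)$ is at most $\log2/\log300$. By the odd $k$, the upper one is at least $\log2/\log(300/\sqrt2)$.
\end{proof}

Using these maps in the base or in the fibers, we see that each part of Theorem \ref{main} fails for $C^1$ maps. Moreover, the formula
$$
F\big((x+8e)/9,\,y\big)=(x,\phi_e(y)),\qquad e\in\{0,1\},
$$
defines a $C^1$ diffeomorphism near a uniformly hyperbolic horseshoe in $\R^3$. Its measure of maximal entropy is the product of an Ahlfors regular measure and $\nu$, so it is not exact dimensional. Thus the Eckmann--Ruelle conjecture is false in class $C^1$. The stable bundle here has no dominated splitting, in agreement with \cite{To}.

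\end{document}
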